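\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}^{\times}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\catex}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
\newcommand{\catp}{\mathrm{Cat}^{\mathrm{poly}}_\infty}
\newcommand{\catd}{\mathrm{Cat}^{\mathrm{dual}}_\infty}
\newcommand{\catdp}{\mathrm{Cat}^{\mathrm{dual,poly}}_\infty}
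\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Motp}{\mathrm{Mot}^{\mathrm{poly}}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Cyc}{\mathrm{CycSp}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Pro}{\mathrm{Pro}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Calk}{\mathrm{Calk}}
\newcommand{\cyc}{\mathrm{cyc}}

\begin{document}

\title{The cyclotomic trace and polynomial functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spaces underlying $K$, $\TC$ and $\TR$, and the maps between them, are functorial in polynomial functors of dualizable stable $\infty$-categories. No connectivity hypothesis is needed. The main step identifies $\TC$ with a completion of $K$-theory along $\THH$.
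\end{abstract}

\maketitle

\section{Introduction}

This note is about non-additive operations on algebraic $K$-theory and on the targets of its trace maps.

Let $\catex$ be the $\infty$-category of small idempotent-complete stable $\infty$-categories and exact functors. Let $\catp$ have the same objects, with all polynomial functors (those which are $n$-excisive for some $n$) as morphisms. Barwick, Glasman, Mathew and Nikolaus proved that the $K$-theory space extends from $\catex$ to $\catp$ \cite[Th.~1.1]{BGMN}. They expected the same of $\TR$, but left this open \cite[Rem.~5.6]{BGMN}. We strengthen their theorem in two directions: we treat $\TR$ and $\TC$ together with $K$, and we allow all dualizable categories.

Write $\catd$ for the $\infty$-category of dualizable presentable stable $\infty$-categories and strongly continuous functors. It contains $\catex$ via $\Ind$, and $K$, $\TC$ and $\TR$ extend to it by work of Efimov \cite{Efi24}. In Definition~\ref{def:poly} we enlarge it to an $\infty$-category $\catdp$ containing $\catp$ as a full subcategory. Two functors to spaces are evidently defined on $\catdp$: the space $\iota(\C)$ of compact objects of $\C$, and the realization $\iota^{\cyc}(\C)$ of the cyclic nerve of $\C^\omega$.

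\begin{theorem}\label{thm:main}
The diagram
\[ \Omega^\infty K \to \Omega^\infty \TC \to \Omega^\infty \TR \]
of functors $\catd \to \mathcal{S}$ extends to $\catdp$. The extensions of $\Omega^\infty K$ and $\Omega^\infty\TC$ are compatible with the maps from $\iota$, and that of $\Omega^\infty\TR$ is compatible with the map from $\iota^{\cyc}$. Subject to this compatibility, each of the three extensions is unique up to contractible choice.
\end{theorem}

Restricting the first functor to $\catp$ gives the functor of \cite[Cor.~4.10]{BGMN}. Here $\TR$ is the big version. This is necessary: the statement fails for $\THH$, for $p$-typical $\TR$, and for every other proper truncation of $\TR$ (Proposition~\ref{prop:sharp}).

The argument of \cite{BGMN} starts from the universal property of $K$-theory, so we need such a property for $\TC$. Let $\Mot$ be the $\infty$-category of localizing motives. Call a map in $\Pro(\Mot)$ a \emph{$\THH$-equivalence} if $\THH$ carries it to an equivalence of pro-$C_k$-spectra for every $k\geq1$, and let $W$ be the class of these maps.

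\begin{theorem}\label{thm:univ}
For all $N,M\in\Mot$, the functor $\THH$ induces an equivalence
\[ \Map_{\Pro(\Mot)[W^{-1}]}(N,M)\simeq \Map_{\Cyc}(\THH(N),\THH(M)). \]
In particular, inverting $W$ turns $\Omega^\infty K=\Map(\mathbf{1},-)$ into $\Omega^\infty\TC$.
\end{theorem}

\begin{remark}
Throughout, $\Cyc$ means \emph{genuine} cyclotomic spectra. If $\THH(\C)$ is bounded below, our $\TC(\C)$ is that of Nikolaus--Scholze \cite[Sec.~II.6]{NS}. In the unbounded case the two definitions need not agree, and we make no claim about theirs.
\end{remark}

\subsection*{Motivation and related work}
The universal degree $\leq n$ construction $\Gamma_n$, and the plan of commuting a localization past restriction to exact functors, are taken from \cite{BGMN}. The closest later work is that of Hilman--Ramzi \cite{HR}. Building on Ramzi--Sosnilo--Winges \cite{RSW}, they show that symmetric powers, and hence $\Gamma_n$, preserve motivic equivalences of small categories, and they recover \cite[Th.~1.1]{BGMN}. We use their result.

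Efimov \cite{Efi25} proved that $\TR$ and $\TC$ are corepresentable in $\Mot$ when restricted to connective rings. Together with \cite{HR}, his formula for $\TR$ leads to operations on $\TR$ of connective rings. He also shows that such rings do not generate $\Mot$. Theorem~\ref{thm:univ} applies to every motive.

Probing $\THH$ by free algebras on negative spheres, through the Dundas--McCarthy theorem, is the method of Ramzi \cite{Ram}. The case $k=1$ of Proposition~\ref{prop:cofree} is closely related to his computation of the endomorphisms of $\THH$. The decomposition in Proposition~\ref{prop:THHsym} is known for dg categories \cite{Nor,ABL}. The cyclic nerve is the unstable $\THH$ of \cite{HNS}.

\subsection*{Notation and conventions}
We write $\Map$ for mapping spaces, $\map$ for mapping spectra, and $h^x=\Map(x,-)$. When forming pro-objects or functor categories on a large $\infty$-category, we pass to a larger universe. A \emph{Karoubi sequence} is a cofiber sequence in $\catd$ whose first map is fully faithful. We use the following results.

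\begin{itemize}
\item[(M1)] \cite{BGT,Efi24,Efi25}. The universal finitary localizing invariant extends to a symmetric monoidal functor $\U\colon\catd\to\Mot$ taking Karoubi sequences to cofiber sequences, and $K=\map(\mathbf 1,\U(-))$. For dualizable $\C$, the colimit functor $\Ind(\C)\to\C$ has a fully faithful left adjoint $\hat y$. It gives a natural Karoubi sequence
\[ \C\xrightarrow{\hat y} B(\C)=\Ind(\C^{\omega_1})\to\Calk(\C), \]
in which $\Calk(\C)$ is compactly generated and $\U B(\C)=0$. Maps inverted by $\U$ are called \emph{motivic equivalences}.
\item[(M2)] \cite[Th.~1.5]{RSW}. The functor $\U\colon\catex\to\Mot$ is the Dwyer--Kan localization at the motivic equivalences. In particular, it is essentially surjective.
\item[(M3)] \cite[Cor.~C]{HR}. The functor $S^n\C=(\C^{\otimes n})_{h\Sigma_n}$ preserves motivic equivalences between compactly generated categories.
\end{itemize}

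\section{Polynomial functors}

\subsection{Polynomial functors of dualizable categories}
Let $F\colon\C\to\D$ be a functor between dualizable categories which preserves filtered colimits. This preservation has a mate $\mu_F\colon\hat yF\to\Ind(F)\hat y$. We call $F$ \emph{assembled} if $\mu_F$ is an equivalence; this is the usual notion of morphism of compactly assembled categories. It has the following properties.
\begin{itemize}
\item[(a)] We have $\mu_{GF}=\Ind(G)\mu_F\circ\mu_GF$. So assembled functors compose. If $G$ is fully faithful and $G$ and $GF$ are assembled, then so is $F$.
\item[(b)] A colimit-preserving $F$ is assembled if and only if it is strongly continuous. To see this, pass to right adjoints in $\mu_F$.
\item[(c)] An object $x$ is compact if and only if $\hat y(x)$ is the constant ind-object $x$. So assembled functors preserve compact objects, and the converse holds if $\C$ is compactly generated.
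\end{itemize}

\begin{definition}\label{def:poly}
A functor between dualizable categories is \emph{polynomial} if it is assembled and $n$-excisive for some $n$. These are the morphisms of $\catdp$. We write $j\colon\catd\to\catdp$ for the inclusion.
\end{definition}

By (c), $\Ind\colon\catp\to\catdp$ is fully faithful.

\begin{cons}[{cf.~\cite[Cons.~4.16]{BGMN}}]
For dualizable $\C$, let $\gamma\colon\C\to\Gamma_n\C$ be the universal $n$-excisive functor, preserving filtered colimits, to a presentable stable $\infty$-category. Thus $\Fun^L(\Gamma_n\C,\D)$ is the $\infty$-category of such functors $\C\to\D$. It is obtained by localizing the spectral presheaves on $\C^{\omega_1}$ at a set of maps, and the objects $\gamma(x)$ generate it.

The construction is functorial in colimit-preserving functors and in natural transformations between them, so it preserves adjunctions. If $\C$ is compactly generated, then $\Gamma_n\C$ is the $\Ind$-completion of the category $\Gamma_n(\C^\omega)$ of \cite{BGMN}, and $\gamma$ preserves compact objects.
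\end{cons}

\begin{lemma}\label{lem:gamma}
$\Gamma_n$ is an endofunctor of $\catd$, and naturally in $\C,\D\in\catd$,
\[ \Map_{\catdp}(\C,\D)\simeq\varinjlim_n\Map_{\catd}(\Gamma_n\C,\D). \]
\end{lemma}

\begin{proof}
Since $\Gamma_n$ preserves adjunctions, it preserves strongly continuous functors, and $\Gamma_n(\hat y)\colon\Gamma_n\C\to\Gamma_nB(\C)$ is fully faithful and strongly continuous. Hence $\Gamma_n\C$ is a retract of a compactly generated category, and so is dualizable. The functor $\Gamma_n(\hat y)\gamma\simeq\gamma\hat y$ is assembled, so $\gamma\colon\C\to\Gamma_n\C$ is assembled by (a).

Let $G\colon\Gamma_n\C\to\D$ preserve colimits. By (a), $G\gamma$ is assembled if and only if $\mu_G$ is an equivalence on the generators $\gamma(x)$. The source and target of $\mu_G$ preserve colimits. So by (b), this holds if and only if $G$ is strongly continuous.
\end{proof}

\subsection{Symmetric powers and motives}
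We now extend (M2) and (M3) to dualizable categories.

\begin{lemma}\label{lem:layers}
We have $\Gamma_0\C=\Sp$, and for $n\geq1$ there is a natural Karoubi sequence $S^n\C\to\Gamma_n\C\to\Gamma_{n-1}\C$.
\end{lemma}

\begin{proof}
The first claim is clear. The $\infty$-category $\Fun^L(S^n\C,\D)$ consists of the symmetric functors $\C^n\to\D$ preserving colimits in each variable. The $n$th cross effect of an $n$-excisive functor is exact in each variable, and it vanishes if and only if the functor is $(n-1)$-excisive \cite[Sec.~6.1]{HA}. So the cross effect is restriction along a functor $i\colon S^n\C\to\Gamma_n\C$ with cofiber $\Gamma_{n-1}\C$.

The cross effect has the fully faithful left adjoint $P\mapsto P(x,\dots,x)_{h\Sigma_n}$, and this adjunction is natural in $\D$. Therefore $i$ has a colimit-preserving right adjoint, with invertible unit.
\end{proof}

\begin{lemma}\label{lem:filtration}
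Let $\A\to\B\to\Q$ be a Karoubi sequence. Then $\U(S^n\B)$ has a natural finite filtration with graded pieces $\U(S^{n-b}\A)\otimes\U(S^b\Q)$, $0\le b\le n$.
\end{lemma}

\begin{proof}
Embed $\Q$ in $\B$ by the right adjoint, which preserves colimits. For $J\subset\{1,\dots,n\}$, let $\ell_J$ be the endofunctor of $\B^{\otimes n}$ which localizes onto $\Q$ in the factors indexed by $J$. Put $\mathcal F_b=\bigcap_{|J|=b+1}\ker\ell_J$, so that $\mathcal F_{-1}=0$ and $\mathcal F_n=\B^{\otimes n}$.

The $\ell_J$ with $|J|=b$ define a functor
\[ \mathcal F_b\to\prod_{|J|=b}\Q^{\otimes J}\otimes\A^{\otimes J^c} \]
with kernel $\mathcal F_{b-1}$. Its right adjoint is the sum of the inclusions. This preserves colimits, and it is fully faithful because $\ell_{J'}$ kills the factor $J$ whenever $J'\not\subset J$. We thus have natural $\Sigma_n$-equivariant Karoubi sequences. Homotopy orbits preserve cofibers, adjunctions and the invertibility of units, so they preserve Karoubi sequences. The orbits of the product above are $S^b\Q\otimes S^{n-b}\A$.
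\end{proof}

\begin{proposition}\label{prop:mot}
\begin{enumerate}
\item $\U\colon\catd\to\Mot$ is the Dwyer--Kan localization at the motivic equivalences.
\item $S^n$ and $\Gamma_n$ preserve motivic equivalences in $\catd$. Hence they induce endofunctors of $\Mot$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $\D=\Calk(\Sp)$. The action of $\Sp^{\omega_1}$ on $\C^{\omega_1}$ gives a natural map $B(\Sp)\otimes\C\to B(\C)$ under $\C$. Both categories have zero motive, so the map of quotients $\D\otimes\C\to\Calk(\C)$ is a motivic equivalence.

Let $\mathcal M$ be the localization of $\catd$. By (M2), the inclusion and $\Calk$ induce functors $\Mot\to\mathcal M$ and $\mathcal M\to\Mot$, and both composites are $\D\otimes-$. The tensor product descends to an action of $\Mot$ on $\mathcal M$, and $\U(\D)=\Sigma\mathbf 1$ is invertible. So both composites are equivalences. Hence $\Mot\to\mathcal M$ is an equivalence, and $\U$ is its inverse.

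(2) Let $f\colon\C\to\C'$ be a motivic equivalence. Then so are $B(f)$ and $\Calk(f)$, and by (M3) so are all their symmetric powers. Apply Lemma~\ref{lem:filtration} to the sequences of (M1). By induction on $n$, the map $f$ induces equivalences on the graded pieces with $b>0$. It also induces one on $\U S^nB(\C)$, and hence on the remaining piece $\U S^n\C$. The claim for $\Gamma_n$ follows from Lemma~\ref{lem:layers}.
\end{proof}

\section{$\TC$ as a completion of $K$-theory}

\subsection{Cyclotomic spectra}
We recall the setting of \cite[Sec.~II.2--3]{NS}. Let $\Sp^{C_k}$ denote genuine $C_k$-spectra and $\Sp^{BC_k}$ spectra with $C_k$-action. Let $\Sp^\T$ denote $\T$-spectra which are genuine for the finite subgroups. An object of $\Sp^{C_k}$ or $\Sp^\T$ is \emph{free} if its geometric fixed points vanish at all nontrivial finite subgroups.

The multiplicative monoid $\N$ of positive integers acts on $\Sp^\T$ by the geometric fixed point functors $\Phi_b=\Phi^{C_b}$, and $\Cyc=(\Sp^\T)^{h\N}$. Hence
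\begin{equation}\label{eq:mapcyc}
\map_{\Cyc}(X',X)=\map_{\T}(X',X)^{h\N},
\end{equation}
where $b$ acts by applying $\Phi_b$. The functor $\Phi_b$ has a fully faithful right adjoint $\Psi_b$, and $\Psi_bZ$ restricts to zero on $C_k$ unless $b\mid k$. We use the same notation for finite cyclic groups. Isotropy separation gives the following.
\begin{itemize}
\item[(IS)] Every $Y\in\Sp^{C_k}$ has a natural finite filtration with graded pieces $\Psi_dY_d$, $d\mid k$. Here $Y_d$ is the free $C_k/C_d$-spectrum determined by $\Phi_dY\in\Sp^{B(C_k/C_d)}$.
\end{itemize}

$\THH$ is a finitary localizing invariant with values in $\Cyc$ \cite{BM12,BGT}, so it defines a colimit-preserving functor $\Mot\to\Cyc$. We may compute it by the cyclic bar construction \cite{ABG,DMPSW}. For a cyclotomic spectrum $X$ we have
\[ \TC(X)=\map_{\Cyc}(\Sph,X),\qquad \TR(X)=\map_{\Cyc}(\widetilde{\THH}(\Sph[t]),X)\simeq\varprojlim_nX^{C_n}, \]
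where $\widetilde{\THH}(\Sph[t])=\bigoplus_{n\ge1}\Sigma^\infty_+\T/C_n$ and the limit runs over the restriction maps; see \cite[Sec.~6]{BM15} and \cite{McC}. The trace $K\to\TC$ is the effect of $\THH$ on maps out of $\mathbf 1$. The map $\TC\to\TR$ is induced by $t\mapsto1$.

A map in $\Pro(\Mot)$ is a \emph{$\THH$-equivalence} if its image in $\Pro(\Sp^{C_k})$ is an equivalence for all $k$.

\begin{lemma}\label{lem:W}
\begin{enumerate}
\item A map is a $\THH$-equivalence as soon as its image in $\Pro(\Sp^{BC_k})$ is an equivalence for all $k$.
\item For $X'\in\Cyc$, the functor $\{M_a\}\mapsto\varprojlim_a\map_{\Cyc}(X',\THH(M_a))$ inverts $\THH$-equivalences.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (IS), since $\Phi_d\THH\simeq\THH$. For (2), by \eqref{eq:mapcyc} it is enough to treat $\map_\T(X',-)$ for $X'\in\Sp^\T$. The class of $X'$ for which the claim holds is closed under colimits and shifts. It contains the generators $\Sigma^\infty_+\T/C_k$, because $(-)^{C_k}$ factors through $\Sp^{C_k}$.
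\end{proof}

\subsection{Free algebras on negative spheres}

\begin{cons}
For a spectrum $V$, let $T(V)$ be the free $\mathbb E_1$-algebra, and let $b(V)$ be the summand of $\U(\Perf\,T(V))$ complementary to $\mathbf 1$. Splitting the cyclic bar construction by word length gives a natural equivalence
\[ \THH(b(V))\simeq\bigoplus_{n\ge1}\T_+\wedge_{C_n}V^{\wedge n} \]
in $\Sp^\T$, where $V^{\wedge n}$ is the norm of $V$ to $C_n$.

Put $B_r=\Sigma^rb(\Sph^{-r})$ for $r\geq0$. The assembly maps $\Sigma b(V)\to b(\Sigma V)$ give maps $B_{r+1}\to B_r$. If $\bar\rho_n$ is the reduced regular representation of $C_n$, then
\begin{equation}\label{eq:Br}
\THH(B_r)\simeq\bigoplus_{n\geq1}\T_+\wedge_{C_n}\Sph^{-r\bar\rho_n}.
\end{equation}
The assembly map of the norm is induced by the diagonal $S^1\to(S^1)^{\wedge n}$. So on the $n$th summand, the transition map is the Euler class $a_n\colon S^0\to S^{\bar\rho_n}$. The summands $n=1$ give compatible classes $\beta_r\in\pi_0\THH(B_r)$.
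\end{cons}

\begin{lemma}\label{lem:surj}
For every motive $M$, the map
\[ \varinjlim_r\pi_0\map(B_r,M)\to\pi_0\THH(M),\qquad f\mapsto f_*\beta_r, \]
is surjective.
\end{lemma}

\begin{proof}
By (M2), $M=\U(\C)$ with $\C\in\catex$. Let $\A_r=\Perf\,T(\Sph^{-r})$. Then $\Fun^{\mathrm{ex}}(\A_r,\C)$ is the $\infty$-category of pairs $(x,f\colon x\to\Sigma^rx)$. In particular, $\A_r$ is compact in $\catex$.

Write $K^{\mathrm{cn}}$ for connective $K$-theory. The main theorem of \cite{HNS} says that $\THH(\C;-)$ is the exact approximation to the $K^{\mathrm{cn}}$-theory of endomorphisms with coefficients in a bimodule. For the shifts of the identity bimodule, it gives natural maps
\[ \tau_r\colon K^{\mathrm{cn}}(\Fun^{\mathrm{ex}}(\A_r,\C))\to\Sigma^r\THH(\C) \]
which send $(x,f)$ to the class of $f$. It also implies that every element of $\pi_0\THH(\C)$ is in the image of $\pi_r(\tau_r)$ for some $r$.

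By \cite[Th.~7.13]{BGT}, the source of $\tau_r$ is corepresented by $\A_r$ in additive motives. So a natural transformation from it to $\Sigma^r\THH$ is determined by its value on $\mathrm{id}_{\A_r}$. For $\tau_r$ this value is $\beta_r$. Hence $\tau_r$ is the composite of the natural map to $\map(\U\A_r,\U\C)$ with evaluation at $\beta_r$. As $\beta_r$ lies in the reduced summand, the lemma follows.
\end{proof}

\subsection{Cofree motives}
Let $R_k\colon\Sp^{C_k}\to\Mot$ be the right adjoint of $\THH\colon\Mot\to\Sp^{C_k}$. Let $\I\subset\Mot$ be the thick subcategory generated by the images of all the $R_k$.

\begin{proposition}\label{prop:cofree}
Let $Y\in\Sp^{C_k}$ be free, and let $Z\in\Sp^\T$ be its coinduction. Then $Z$ is free, and the counit $\epsilon\colon\THH(R_kY)\to Z$ is an equivalence on underlying spectra.
\end{proposition}

\begin{proof}
The Wirthm\"uller isomorphism gives $Z\simeq\Sigma^{-1}\T_+\wedge_{C_k}Y$, which is free. Consider
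\begin{equation}\label{eq:comp}
\varinjlim_r\pi_0\map(B_r,R_kY)\to\pi_0\THH(R_kY)\xrightarrow{\epsilon}\pi_0Z.
\end{equation}
By adjunction and \eqref{eq:Br}, the first term is
\[ \varinjlim_r\prod_{n\geq1}\pi_0(S^{r\bar\rho_n}\wedge Z)^{C_n}, \]
with transition maps $\prod a_n$. The composite \eqref{eq:comp} is the projection to the factor $n=1$. We claim that the other factors contribute nothing.

There are finitely many $n>1$ dividing $k$. For each of them, the colimit is $\pi_0\Phi^{C_n}Z=0$.

Suppose $n\nmid k$, and put $g=\gcd(n,k)<n$. As a $(C_n\times C_k)$-space, $\T$ has a cell structure with one orbit of vertices and one orbit of edges, both with stabilizer $C_g$. So the restriction of $Z$ to $C_n$ is an extension of two spectra induced from $C_g$. The class $a_n$ acts by zero on such spectra, because $\bar\rho_n$ has a nonzero $C_g$-fixed vector. Thus any two consecutive transition maps compose to zero on the $n$th factor. This bound is uniform in $n$, so the product over all $n\nmid k$ has zero colimit.

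The composite \eqref{eq:comp} is therefore bijective. Its first map is surjective by Lemma~\ref{lem:surj}, so $\pi_0(\epsilon)$ is bijective. Now apply this to all shifts of $Y$.
\end{proof}

\begin{lemma}\label{lem:coind}
Let $X\in\Cyc$, let $Z\in\Sp^\T$ be free, and let $\epsilon\colon X\to Z$ be a map in $\Sp^\T$ which is an equivalence on underlying spectra. Then $\epsilon$ induces an equivalence $\map_{\Cyc}(X',X)\simeq\map_\T(X',Z)$ for all $X'\in\Cyc$.
\end{lemma}

\begin{proof}
The maps $\Phi_bX\simeq X\to Z$ are adjoint to a map $X\to\prod_b\Psi_bZ$. After restriction to $C_k$, only the factors with $b\mid k$ remain. The geometric $C_k$-fixed points of the target are thus $\bigoplus_{b\mid k}\Phi^{C_{k/b}}Z$, which is the underlying spectrum of $Z$. On geometric $C_k$-fixed points our map is then $\epsilon$. So it is an equivalence in $\Sp^\T$.

It follows that
\[ \map_\T(X',X)\to\prod_{b\in\N}\map_\T(X',Z),\qquad f\mapsto(\epsilon\circ\Phi_bf)_b, \]
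is an equivalence. This is the map, adjoint to $\epsilon_*$, from the $\N$-spectrum $\map_\T(X',X)$ to the $\N$-spectrum coinduced from $\map_\T(X',Z)$. Take homotopy fixed points and use \eqref{eq:mapcyc}.
\end{proof}

\begin{proposition}\label{prop:ff}
For $N\in\Mot$ and $E\in\I$, the map
\[ \map(N,E)\to\map_{\Cyc}(\THH(N),\THH(E)) \]
is an equivalence.
\end{proposition}

\begin{proof}
Since $\Phi_d\THH\simeq\THH$, we have $R_k\Psi_d\simeq R_{k/d}$. By (IS), $\I$ is therefore generated by the objects $R_kY$ with $Y$ free, and we may take $E$ to be one of these. Compose the map in question with $\epsilon_*\colon\map_{\Cyc}(\THH(N),\THH(E))\to\map_\T(\THH(N),Z)$. The composite is an equivalence by adjunction. The map $\epsilon_*$ is one by Proposition~\ref{prop:cofree} and Lemma~\ref{lem:coind}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:univ}}\label{sec:univ}
We prove a slightly stronger statement. For $N\in\Mot$, define a functor on $\Pro(\Mot)$ by
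\[ H^N(\{M_a\})=\varprojlim_a\Map_{\Cyc}(\THH(N),\THH(M_a)). \]

\begin{theorem}\label{thm:univ2}
The map $h^N\to H^N$ exhibits $H^N$ as the initial functor under $h^N$ which inverts $W$.
\end{theorem}

This implies Theorem~\ref{thm:univ}, because that initial functor is corepresented by $N$ in $\Pro(\Mot)[W^{-1}]$.

\begin{proof}
View pro-objects as left exact functors to spaces. Restricting them to $\I$ defines a left adjoint $P$ to the inclusion $\Pro(\I)\subset\Pro(\Mot)$. It inverts a map $f$ if and only if $\map(f,R_kY)$ is an equivalence for all $k$ and $Y$. By adjunction, this means exactly that $f\in W$.

So $\Pro(\Mot)[W^{-1}]\simeq\Pro(\I)$, and the initial $W$-inverting functor under any $F$ is $F\circ P$. Now $h^NP\to H^NP$ is an equivalence by Proposition~\ref{prop:ff}, and $H^N\to H^NP$ is an equivalence by Lemma~\ref{lem:W}(2).
\end{proof}

\section{The main result}

\subsection{$\THH$ of symmetric powers}
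Our next task is to show that $\Gamma_n$ preserves $W$. For $\D\in\catex$ with an automorphism $\phi$, let $\THH(\D;\phi)$ be the coend of $\map(x,\phi y)$. This is a symmetric monoidal functor of the pair $(\D,\phi)$. A local system $\D\colon X\to\catex$ thus gives a local system of spectra $\mathrm{tr}(\D)$ on the free loop space $\mathcal LX$.

If $\sigma_l$ is the cyclic permutation, edgewise subdivision gives a natural equivalence
\begin{equation}\label{eq:sd}
\THH(\C^{\otimes l};\sigma_l)\simeq\THH(\C)\quad\text{in }\Sp^{BC_l}.
\end{equation}
Here $C_l$ acts on the left by permuting the factors and on the right through $\T$; see \cite[Sec.~1]{BHM} and \cite{CLMPZ}.

\begin{lemma}\label{lem:orbits}
Let $p\colon BH\to BH'$ be induced by a surjection of finite groups, and let $\D\colon BH\to\catex$. Then the natural map $(\mathcal Lp)_!\,\mathrm{tr}(\D)\to\mathrm{tr}(p_!\D)$ is an equivalence.
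\end{lemma}

\begin{proof}
Let $G$ be the kernel and $\pi\colon\D\to\D_{hG}$ the projection. The image of $\pi$ generates, and $\map(\pi x,\pi y)=\bigoplus_{g\in G}\map(x,gy)$. At $h'\in H'$, the map in question is
\[ \Big(\bigoplus_{h\mapsto h'}\THH(\D;h)\Big)_{hG}\to\THH(\D_{hG};h'). \]
This is the case $M=\map(-,h'-)$ of the map $\THH(\D;\pi^*M)_{hG}\to\THH(\D_{hG};M)$, which is defined for every $\D_{hG}$-bimodule $M$.

Both sides preserve colimits in $M$, so we may take $M=\map(-,\pi y)\otimes\map(\pi x,-)$. Then $\THH(\D;\pi^*M)=\bigoplus_{g,g'\in G}\map(g'x,gy)$, and $G$ permutes the summands freely. The orbits are $\map(\pi x,\pi y)=\THH(\D_{hG};M)$, as required.
\end{proof}

\begin{proposition}\label{prop:THHsym}
For $n,k\geq1$, the functor $\THH\circ S^n\colon\Mot\to\Sp^{BC_k}$ factors through $\THH\colon\Mot\to\Sp^{BC_m}$, where $m=(nk)!$. Consequently, the extension of $\Gamma_n$ to $\Pro(\Mot)$ preserves $W$.
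\end{proposition}

\begin{proof}
By (M2), it is enough to give a factorization natural in $\C\in\catex$. With its $C_k$-action, $(S^n\C)^{\otimes k}$ is $p_!(\C^{\otimes nk})$ for $p\colon B(\Sigma_n\wr C_k)\to BC_k$. By \eqref{eq:sd} and Lemma~\ref{lem:orbits}, $\THH(S^n\C)\in\Sp^{BC_k}$ is the restriction of $(\mathcal Lp)_!\,\mathrm{tr}(\C^{\otimes nk})$ to the component of $\sigma_k$.

The local system $\mathrm{tr}(\C^{\otimes nk})$ is pulled back from $\mathcal LB\Sigma_{nk}$. The component of a permutation with $e_l$ cycles of length $l$ is $\prod_lB(C_l\wr\Sigma_{e_l})$. By monoidality, the local system on this component is
\[ \bigotimes_l\THH(\C^{\otimes l};\sigma_l)^{\otimes e_l}. \]
Every $l$ which occurs divides $m$. So by \eqref{eq:sd}, this is a functor of $\THH(\C)\in\Sp^{BC_m}$, which proves the first claim.

Every functor preserves equivalences of pro-objects. By Lemma~\ref{lem:W}(1), $S^n$ therefore preserves $W$. The claim for $\Gamma_n$ follows by induction from Lemma~\ref{lem:layers}.
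\end{proof}

\subsection{Generalities on localizations}
The following is a variant of \cite[Cor.~4.15]{BGMN}. Let $j\colon\A\to\B$ be a functor and $V$ a class of maps in $\A$. Let $L$ be the localization of $\Fun(\A,\mathcal S)$ onto the functors inverting $V$. Let $L'$ be the localization of $\Fun(\B,\mathcal S)$ onto those inverting $j(V)$. Recall that $Lh^x=\Map_{\A[V^{-1}]}(x,-)$.

\begin{lemma}\label{lem:formal}
Suppose that $L$ inverts $j^*h^{j(v)}$ for every $v\in V$. Then for every $F\colon\B\to\mathcal S$, the map $j^*F\to j^*L'F$ exhibits its target as $Lj^*F$.
\end{lemma}

\begin{proof}
The functor $j^*L'F$ inverts $V$. The map $F\to L'F$ lies in the strongly saturated class generated by the maps $h^{j(v)}$. Since $Lj^*$ preserves colimits and inverts these generators, it inverts the whole class.
\end{proof}

\subsection{The universal property with polynomial functors}
For a small $\infty$-category $I$, put $N_I=\U(\Fun(I^{\mathrm{op}},\Sp))$. For dualizable $\C$, define
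\begin{gather*}
\iota_I(\C)=\Fun(I,\C^\omega)^\simeq,\qquad K_I(\C)=\Map(N_I,\U\C),\\
H_I(\C)=\Map_{\Cyc}(\THH(N_I),\THH(\C)).
\end{gather*}
By (c), $\iota_I$ is a functor on $\catdp$. Its restriction to $\catd$ is corepresented by $\Fun(I^{\mathrm{op}},\Sp)$, so there are maps $j^*\iota_I\to K_I\to H_I$.

We call a functor $E\colon\catd\to\mathcal S$ \emph{motivic} if it factors through $\Mot$. We call it \emph{$\THH$-local} if, in addition, $\{M_a\}\mapsto\varprojlim_aE(M_a)$ inverts $W$. A functor on $\catdp$ has one of these properties if its restriction does. By Lemma~\ref{lem:W}(2), $\Omega^\infty\TC$ and $\Omega^\infty\TR$ are $\THH$-local.

\begin{theorem}\label{thm:tech}
The maps $j^*\iota_I\to K_I\to H_I$ extend, functorially in $I$, to maps $\iota_I\to\widetilde K_I\to\widetilde H_I$ of functors on $\catdp$. Moreover:
\begin{enumerate}
\item $\Map(\widetilde K_I,E)\simeq\Map(\iota_I,E)$ for motivic $E\colon\catdp\to\mathcal S$;
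\item $\Map(\widetilde H_I,E)\simeq\Map(\iota_I,E)$ for $\THH$-local $E\colon\catdp\to\mathcal S$.
\end{enumerate}
The analogues of (1) and (2) hold for $K_I$ and $H_I$ on $\catd$.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:formal} twice.

First take $j\colon\catd\to\catdp$ and the motivic equivalences. By Lemma~\ref{lem:gamma}, $j^*h^{\C}=\varinjlim_nh^{\Gamma_n\C}$. So the hypothesis of Lemma~\ref{lem:formal} follows from Proposition~\ref{prop:mot}(2). Put $\widetilde K_I=L'\iota_I$. It satisfies (1), and it restricts to $K_I$ by Proposition~\ref{prop:mot}(1).

Let $\Motp$ be the localization of $\catdp$ at the motivic equivalences, and write $j\colon\Mot\to\Motp$ for the induced functor. Applying the conclusion of Lemma~\ref{lem:formal} to $h^\C$ gives, naturally in $M,M'\in\Mot$,
\[ \Map_{\Motp}(jM,jM')\simeq\varinjlim_n\Map_{\Mot}(\Gamma_nM,M'). \]

Now take $j\colon\Pro(\Mot)\to\Pro(\Motp)$ and the class $W$. By the last formula, $j^*h^{jM}\simeq h^{\Gamma M}$ naturally in the pro-motive $M$, where $\Gamma M=\varprojlim_n\Gamma_nM$ is formed in $\Pro(\Mot)$. The class $W$ is closed under cofiltered limits. So $\Gamma$ preserves $W$ by Proposition~\ref{prop:THHsym}, and Lemma~\ref{lem:formal} applies again.

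For a functor $F$ on $\Motp$, let $\widehat F$ be its right Kan extension to $\Pro(\Motp)$, so that $\widehat F(\{M_a\})=\varprojlim_aF(M_a)$. Take $F=\widetilde K_I$. Then $j^*\widehat F=h^{N_I}$, and hence $j^*L'\widehat F\simeq H^{N_I}$ by Theorem~\ref{thm:univ2}. Define $\widetilde H_I$ by restricting $L'\widehat F$ to $\Motp$, and then to $\catdp$. It receives a map from $\widetilde K_I$ which extends $K_I\to H_I$. Every step is functorial in $I$.

If $E$ is $\THH$-local, then $\widehat E$ inverts $j(W)$. Therefore
\[ \Map(\widetilde H_I,E)\simeq\Map(L'\widehat F,\widehat E)\simeq\Map(\widehat F,\widehat E)\simeq\Map(\widetilde K_I,E)\simeq\Map(\iota_I,E), \]
which is (2). The same computation with $\Mot$ in place of $\Motp$ gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For $I=*$ we get $\iota$, $\Omega^\infty K$ and $\Omega^\infty\TC$. To reach $\TR$, let $Z_q$ be the category obtained from $[q]$ by freely adjoining an arrow $q\to0$. These form a cosimplicial category, and by definition $\iota^{\cyc}=|\iota_{Z_\bullet}|$. Note that $N_{Z_0}=\U(\Perf\,\Sph[t])$. The augmentation $t\mapsto0$ thus gives $H_{Z_0}=\Omega^\infty(\TC\times\TR)$.

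\begin{lemma}\label{lem:TR}
There is a natural equivalence $|H_{Z_\bullet}|\simeq\Omega^\infty\TR$, under which $H_{Z_0}\to|H_{Z_\bullet}|$ is the projection.
\end{lemma}

\begin{proof}
Let $\bar N_q$ be the cofiber of the map $\mathbf 1^{\oplus(q+1)}\to N_{Z_q}$ induced by the inclusion of the objects. This map has a retraction, obtained by sending all generating arrows to zero.

Each vertex $v$ gives a fully faithful functor $Z_0\to Z_q$. The quotient of $\Fun(Z_q^{\mathrm{op}},\Sp)$ by $\Fun(Z_0^{\mathrm{op}},\Sp)$ consists of the presheaves vanishing at $v$. These are the presheaves on the linear quiver formed by the other $q$ vertices, whose representables form a full exceptional collection. So the cofiber of $N_{Z_0}\to N_{Z_q}$ is $\mathbf 1^{\oplus q}$, via those vertices. Hence $\bar N_0\to\bar N_q$ is an equivalence. By two-out-of-three, the cosimplicial object $\bar N_\bullet$ is essentially constant.

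We obtain a levelwise split fiber sequence of simplicial spectra
\[ \TR(\C)\to\map_{\Cyc}(\THH(N_{Z_\bullet}),\THH(\C))\to\TC(\C)^{\times(\bullet+1)}. \]
Because it is split, it remains a cofiber sequence on connective covers. The last term is the \v Cech nerve of $\TC(\C)\to0$, so its connective cover has zero realization. As $\Omega^\infty$ preserves realizations of connective spectra, we get $\Omega^\infty\TR\simeq|H_{Z_\bullet}|$.

Finally, the diagram $\Sph\rightleftarrows0$ of shape $Z_1$ gives a map $N_{Z_1}\to\mathbf 1$. Its two restrictions to $N_{Z_0}$ are the augmentation and zero. So the summand $\TC$ of $H_{Z_0}$ maps to zero in the realization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:tech} and the map $Z_\bullet\to*$ give maps of functors on $\catdp$,
\[ \iota\to\widetilde K_*\to\widetilde H_*\to|\widetilde H_{Z_\bullet}|\leftarrow\iota^{\cyc}. \]
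By Lemma~\ref{lem:TR}, the three middle terms restrict to $\Omega^\infty K\to\Omega^\infty\TC\to\Omega^\infty\TR$. The last of these maps is the usual one, since $Z_0\to*$ induces $t\mapsto1$.

For uniqueness, let $F\to\widetilde E$ be one of $\iota\to\widetilde K_*$, $\iota\to\widetilde H_*$ or $\iota^{\cyc}\to|\widetilde H_{Z_\bullet}|$. Let $F\to E'$ be another extension of $j^*F\to j^*\widetilde E$. Then $E'$ is motivic, and in the last two cases it is $\THH$-local. By Theorem~\ref{thm:tech}, after totalizing in the third case, both $\Map_{F/}(\widetilde E,E')$ and $\Map_{j^*F/}(j^*\widetilde E,j^*E')$ are contractible. So $\widetilde E$ is an initial object of the $\infty$-category of extensions. That $\infty$-category is a space, because $j^*$ is conservative. Hence it is contractible.
\end{proof}

\section{Applications and sharpness}

\begin{example}[Exterior powers]
For a commutative ring $R$, the derived exterior powers are polynomial endofunctors of $\Perf(R)$ \cite[Th.~2.19]{BGMN}. They therefore give operations $\lambda^n$ on the spaces $\Omega^\infty\TC(R)$ and $\Omega^\infty\TR(R)$, which commute with the cyclotomic trace.

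Now let $\C$ be a $\mathbb Q$-linear rigid symmetric monoidal category, such as sheaves of rational complexes on a compact Hausdorff space. The functor $\C\to\C^{\otimes n}$, $x\mapsto x^{\boxtimes n}$, is assembled, by the argument used for $\gamma$ in Lemma~\ref{lem:gamma}. The multiplication $\C^{\otimes n}\to\C$ is strongly continuous. So the $n$th tensor power is polynomial, and so is its retract $\bigwedge^n$. We obtain operations $\lambda^n$ on the continuous $K$-theory space of $\C$, even when $\C$ is not compactly generated.
\end{example}

\begin{example}[Perfect $\mathbb F_p$-algebras]
By \cite[Prop.~5.3]{BGMN}, if $F\colon\catp\to\mathcal S$ is an additive invariant and $R$ is a perfect $\mathbb F_p$-algebra, then $p$ is invertible on $\pi_iF(\Perf(R))$ for $i\geq1$. Theorem~\ref{thm:main} lets us take $F=\Omega^\infty\TR$. Since $\TR(R)$ is $p$-complete, $\pi_i\TR(R)=0$ for $i\geq1$. This vanishing is known (see \cite{HM} for perfect fields). The derivation is the route to B\"okstedt's theorem proposed in \cite[Rem.~5.6]{BGMN}.
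\end{example}

We end by showing that $\TR$ cannot be replaced by a truncation. For a nonempty set $S$ of positive integers closed under divisors, put $\TR_S=\varprojlim_{n\in S}\THH^{C_n}$. This includes $\THH$, each $\THH^{C_n}$, and $p$-typical $\TR$.

\begin{proposition}\label{prop:sharp}
If $S$ is not the set of all positive integers, then $\Omega^\infty\TR_S$ has no extension to $\catp$ compatible with the map from $\iota^{\cyc}$.
\end{proposition}

\begin{proof}
The ghost map identifies $\pi_0\TR_S(\mathbb Q)$ with $\mathbb Q^S$, and it sends the class of an endomorphism $f$ to $(\mathrm{trace}(f^d))_{d\in S}$ \cite{HM,CLMPZ}. Choose $m\notin S$, so that no multiple of $m$ lies in $S$. Let $f$ be the cyclic permutation of $\mathbb Q^m$. Then $f$ has class zero, as does the endomorphism of the zero object. But $\bigwedge^mf=\pm1$ has nonzero class, while $\bigwedge^m0=0$. So $\bigwedge^m$ induces no compatible map on $\pi_0\TR_S(\mathbb Q)$.
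\end{proof}

\end{document}
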